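\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bt}{\mathbf t}
\newcommand{\bb}{\mathbf b}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\bk}{\boldsymbol\kappa}
\newcommand{\bom}{\boldsymbol\omega}
\newcommand{\btau}{\boldsymbol\tau}
\newcommand{\tO}{\widetilde\Omega}
\newcommand{\tchi}{\widetilde\chi}
\newcommand{\Hs}{\mathscr H^2}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cG}{\mathcal G}
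\newcommand{\cW}{\mathcal W}
\newcommand{\cK}{\mathcal K}
\newcommand{\cB}{\mathcal B}
\newcommand{\diff}[1]{\Big[\!\!\Big[#1\Big]\!\!\Big]}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{Error estimates for the viscous string and slender jet approximations of the Navier--Stokes system\\ with surface tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the equations of a curved viscous string, which include the slender jet equations of Eggers and Dupont, from the three-dimensional Navier--Stokes system with a free surface and surface tension. A relative energy measures the distance between a weak solution describing a thread of radius $\eps$ and a smooth solution of the string equations. If the tension of the string is positive, then for prepared data the mean square errors in the velocity and in the relative cross-sectional area are of order $\eps^2$. This holds on every compact time interval on which the string stays smooth and embedded. We assume no symmetry and no bound on the three-dimensional flow beyond the energy inequality. For straight jets with a rotational symmetry the sign of the tension plays no role. Without symmetry, we show that the stability estimate fails for every straight jet whose initial tension is negative somewhere.
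\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the Navier--Stokes system for a thread of viscous liquid,
\begin{equation}\label{NS}
\begin{gathered}
\partial_t\chi+u\cdot\nabla\chi=0,\qquad \Div u=0,\\
\partial_t(\rho_\chi u)+\Div(\rho_\chi u\otimes u)-\Div(2\mu_\chi Du)+\nabla p=-\eps\sigma(\Div n)\,n\,\Hs|_{\partial\Omega(t)}
\end{gathered}
\end{equation}
in $(0,T)\times\mathbb M$. Here $\mathbb M=\R^3$ for a closed loop and $\mathbb M=\R^2\times\T$, $\T=\R/\mathbb Z$, for a periodic jet. The liquid fills a set $\Omega(t)$ with indicator function $\chi$ and outer normal $n$, and $Du$ is the symmetric gradient of the velocity. The density and the viscosity are
\[
\rho_\chi=\chi+\rho_g(1-\chi),\qquad \mu_\chi=\mu\chi+\mu_g(1-\chi).
\]
The numbers $\mu,\sigma>0$ are fixed, and $\eps\to0$ is the scale of the radius. We admit both the one-phase problem, $\rho_g=\mu_g=0$, and a light ambient gas, $\rho_g,\mu_g>0$.

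The expected limit is a moving curve $\Gamma(t,m)$, parametrized by mass $m\in\T$, which solves the \emph{viscous string equations}
\begin{equation}\label{string}
\Gamma_{tt}=\partial_m(N\bt),\qquad N=3\mu R^2\alpha+\sigma R,
\end{equation}
where
\[
R=|\Gamma_m|^{-1/2},\qquad \bt=R^2\Gamma_m,\qquad \alpha=-2R_t/R .
\]
Thus $\eps R$ is the radius, $\bt$ the unit tangent, $\alpha$ the stretching rate and $N$ the tension. We call a solution \emph{straight} if $\mathbb M=\R^2\times\T$ and $\Gamma$ is a positively oriented parametrization of the $x_3$-axis. With $z=x_3$ and the axial velocity $v$, the Eulerian form of \eqref{string} is then the \emph{slender jet system}
\begin{equation}\label{ED}
R_t+vR_z+\tfrac12Rv_z=0,\qquad v_t+vv_z=3\mu\frac{(R^2v_z)_z}{R^2}-\sigma\Big(\frac1R\Big)_z .
\end{equation}

These models are basic tools in the study of drop formation and fibre spinning, see Eggers and Villermaux \cite{EV}. Eggers and Dupont \cite{ED} obtained \eqref{ED} from a Taylor expansion in the radial variable, and Dewynne et al.\ \cite{DOW} treated extensional flows with general cross-sections. Equations for curved threads were derived by Entov and Yarin \cite{EY}, Ribe \cite{Ribe}, Marheineke and Wegener \cite{MW} and Pitrou \cite{Pitrou}. All these derivations are formal. Rigorous work on jets deals either with the reduced equations, e.g.\ Constantin et al.\ \cite{CDNP}, or with the three-dimensional problem at fixed thickness, e.g.\ Ceci and Hagen \cite{CH}.

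Thin limits have been justified for layers lying on a solid bottom. G\"unther and Prokert \cite{GP} derived the thin film equation from Stokes flow, Bresch and Noble \cite{BN} derived the viscous shallow water system, and Ueno and Iguchi \cite{UI} treated falling films. Recently Yu \cite{Yu} obtained the thin film equation from two-dimensional Navier--Stokes flow with large variations of the thickness. These results are proved by high order estimates for regular solutions. We know of no published convergence theorem for \eqref{string} or \eqref{ED}. A free thread differs from a layer in two respects. Its surface energy is concave in the cross-sectional area, which causes the Rayleigh--Plateau instability. It can also move sideways at almost no viscous cost, and it buckles under compression, see Buckmaster et al.\ \cite{BNT}.

We prove that every weak solution of \eqref{NS} with prepared data follows a given smooth solution of \eqref{string}, with an error $O(\eps^2)$, provided that $N>0$ and the gas is light enough. The curve may have any embedded shape and may undergo large deformations. For symmetric flows we obtain \eqref{ED} with no condition on $N$. In the presence of a gas the weak solutions exist globally. In the one-phase case our estimate holds for classical and weak solutions as long as they exist; we do not prove that a classical solution stays smooth up to time $T$.

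The proof rests on the relative energy method of Dafermos \cite{Daf}. Fischer and Hensel \cite{FH} extended this method to flows with surface tension and proved weak--strong uniqueness, using a height function to compare the two interfaces. Their constants depend on the curvature of the reference interface, which is here of order $1/\eps$. To obtain uniform constants we measure the surface energy by the isoperimetric deficits of the cross-sections, which are insensitive to sideways displacements. We also add to the energy a term that stores the work of the viscous tension on such displacements. This term has no sign, and the condition $N>0$ makes the sum coercive. Finally, we treat the irregular part of the surface as a crack and use the Korn inequality of Cagnetti, Chambolle and Scardia \cite{CCS}.

Section~\ref{sec:pre} contains the notions of solution, the comparison fields and the relative energy. Section~\ref{sec:geo} describes the sets of small relative energy. The error estimates are proved in Section~\ref{sec:err}, and their failure under negative tension in Section~\ref{sec:neg}.

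\section{Preliminaries}\label{sec:pre}

We write $a\lesssim b$ or $a=O(b)$ for a bound with a constant independent of $\eps$, $\rho_g$, $\mu_g$ and the solution of \eqref{NS}, and $a\approx b$ for bounds in both directions. The symbol $\|\cdot\|$ denotes the $L^2$ norm over the domain of the function. The perimeter and the reduced boundary of a set $E$ are $P(E)$ and $\partial^*E$. Standard facts on sets of finite perimeter are taken from \cite{AFP}.

\subsection{Dissipative solutions}

As in \cite{FLMS}, we allow an error in the momentum equation which is dominated by a defect in the energy.

\begin{Definition}\label{def:weak}
A pair $(\chi,u)$ is a \emph{dissipative solution} of \eqref{NS} with data $(\Omega_0,u_0)$ if the following holds.
\begin{itemize}
\item $\chi=1_{\Omega(t)}\in C([0,T];L^1)\cap L^\infty(0,T;BV)$. The field $u$ is measurable, $u(t)\in H^1_{\rm loc}(\mathbb M)$ for a.e.\ $t$, $\sqrt{\rho_\chi}u\in L^\infty L^2$, $\sqrt{\mu_\chi}Du\in L^2L^2$ and $\rho_\chi\Div u=0$.
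\item For all $\varphi\in C_c^\infty([0,T]\times\mathbb M)$ and all $t$,
\begin{equation}\label{W1}
\Big[\int_\Omega\varphi\Big]_0^t=\int_0^t\!\!\int_\Omega(\partial_t\varphi+u\cdot\nabla\varphi).
\end{equation}
\item There is $0\le\mathfrak D\in L^\infty(0,T)$ such that, for a.e.\ $t$,
\begin{equation}\label{W2}
\Big[\int\tfrac12\rho_\chi|u|^2+\eps\sigma P(\Omega)\Big]_0^t+\mathfrak D(t)+\int_0^t\!\!\int2\mu_\chi|Du|^2\le0 .
\end{equation}
\item For every solenoidal $\varphi\in C_c^\infty([0,T]\times\mathbb M;\R^3)$ and a.e.\ $t$,
\begin{multline}\label{W3}
\bigg|\Big[\int\rho_\chi u\cdot\varphi\Big]_0^t-\int_0^t\!\!\int\Big(\rho_\chi u\cdot(\partial_t\varphi+u\cdot\nabla\varphi)-2\mu_\chi Du:D\varphi\Big)\\
-\eps\sigma\int_0^t\!\!\int_{\partial^*\Omega}n\cdot D\varphi\,n\bigg|\le3\int_0^t\mathfrak D\,\|D\varphi\|_{L^\infty}.
\end{multline}
\end{itemize}
\end{Definition}

Classical solutions are dissipative solutions with $\mathfrak D=0$. In the one-phase case one extends $u$ outside $\Omega$ in any way. The next result is a simple variant of the existence theorem of Abels \cite{Abels}.

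\begin{Proposition}\label{prop:ex}
Let $\rho_g,\mu_g>0$. Let $\Omega_0$ be bounded and smooth, and let $u_0$ be an $L^2$ limit of solenoidal $C_c^\infty$ fields. Then a dissipative solution exists for every $T$. If the data are invariant under a rotation of finite order about the $x_3$-axis, the solution can be chosen invariant.
\end{Proposition}

\begin{proof}
Take linearly independent solenoidal fields $\varphi_1,\varphi_2,\ldots\in C_c^\infty$ whose span is dense among such fields in $C^1\cap H^1$. We seek $u^k(t)$ in the span of the first $k$ of them, with $u^k(0)\to u_0$. We let $\Omega^k(t)$ be the image of $\Omega_0$ under the flow of $u^k$, and require the left side of \eqref{W3} to vanish for $\varphi_1,\dots,\varphi_k$. This is a locally Lipschitz ordinary differential equation for the coefficients and for the flow map in $C^1(\overline{\Omega_0})$. Testing with $u^k$ gives the energy equality, so the solution is global.

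The functions $\chi^k$ are bounded in $L^\infty BV$. The fluxes $\chi^ku^k$ are bounded in $L^\infty L^1$, which controls $\partial_t\chi^k$ and the first moments of $\chi^k$. Along a subsequence, $\chi^k\to\chi$ in $C([0,T];L^1)$ and $u^k\rightharpoonup u$ weakly-$*$ in $L^\infty L^2\cap L^2H^1$. Let $\mathfrak D_1,\mathfrak D_2\ge0$ be the weak-$*$ limits in $L^\infty(0,T)$ of $\frac12\|\sqrt{\rho_{\chi^k}}u^k-\sqrt{\rho_\chi}u\|^2$ and of $P(\Omega^k)-P(\Omega)$. Then \eqref{W1} and \eqref{W2} hold with $\mathfrak D=\mathfrak D_1+\eps\sigma\mathfrak D_2$.

The convective term contributes at most $2\int\mathfrak D_1\|D\varphi\|_{L^\infty}$ to \eqref{W3}. For a continuous, compactly supported field $\nu$ with $|\nu|\le1$ and a unit vector $n$,
\[
\big|n\otimes n-n\otimes\nu-\nu\otimes n+(\nu\cdot n)\,\nu\otimes\nu\big|\le3(1-\nu\cdot n).
\]
Surface integrals that are linear in the normal pass to the limit. Letting $\nu$ approximate the normal of $\Omega$, we see that the surface term contributes at most $3\eps\sigma\int\mathfrak D_2\|D\varphi\|_{L^\infty}$. In the invariant case we use invariant fields $\varphi_k$ and average a general test function over the rotations.
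\end{proof}

\subsection{Strong solution and comparison fields}\label{ss:strong}

\begin{Definition}
A \emph{strong solution} of \eqref{string} is a solution $\Gamma\in C^\infty([0,T]\times\T;\mathbb M)$ such that every $\Gamma(t,\cdot)$ is an embedding.
\end{Definition}

\begin{Remark}
Every smooth embedded closed curve $\Gamma_0$, parametrized with constant speed $R^{-2}$, gives a global strong solution $\Gamma_0(m+ct)$, where $c^2=\sigma R^3$. Its tension is $\sigma R>0$. A strong solution that starts from rest also has positive tension on an initial time interval.
\end{Remark}

We fix a strong solution and put $\partial_s=R^2\partial_m$, $\bk=\bt_s$ and $\Phi=3\mu R^2\alpha$. The cross-sections will rotate with the angular velocity $\bom=\bt\times\bt_t+\omega\bt$, where
\begin{equation}\label{spin}
\omega_t-\alpha\omega=\mu R^{-4}\partial_s(R^4\psi)-\tfrac32\mu\,\bk\cdot\bom_s,\qquad \psi=\bt\cdot\bom_s,\qquad \omega(0)=0.
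\end{equation}
This is the axial torque balance of viscous rod theory, cf.\ \cite{Ribe}. It is a linear uniformly parabolic equation for $\omega$, so it has a smooth solution on $[0,T]$. We choose a smooth positively oriented orthonormal frame $(\bd_1,\bd_2,\bt)$ with $\partial_t\bd_i=\bom\times\bd_i$. For straight solutions $\bom=0$ and we take $\bd_i=\be_i$.

Points near the curve are written as $x=\Gamma(t,m)+Y$ with $Y\perp\bt$. With $J=1-\bk\cdot Y$ we have
\begin{equation}\label{grad}
\nabla m=R^2\bt/J,\qquad \nabla Y=I-\bt\otimes\bt/J,\qquad \Div\bt=0 .
\end{equation}
Near the curve we define
\begin{gather*}
Y^\perp=\bt\times Y,\qquad \btau=\bt+\frac{R_s}{RJ}Y,\qquad \bb=\tfrac32\alpha\bk+\bt\times\bom_s,\qquad \beta=\frac{\alpha_s}4+\frac{3\alpha R_s}{2R},\\
u^0=\Gamma_t+\bom\times Y-\tfrac12\alpha Y,\qquad q=\beta|Y|^2\bt-\tfrac12(\bb\cdot Y)Y+\tfrac14|Y|^2\bb,\\
\alpha_1=\alpha+\bb\cdot Y,\qquad H=\frac{2J-1}{RJ},\qquad
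\mathbb S=3\mu\alpha_1\,\btau\otimes\btau+\mu\psi\,(\btau\otimes Y^\perp+Y^\perp\otimes\btau).
\end{gather*}
We extend $\alpha_1$, $H$ and $\mathbb S$ to smooth functions with compact support. None of these fields depends on $\eps$.

\begin{Lemma}[Consistency]\label{lem:U}
There is a solenoidal field $U\in C_c^\infty([0,T]\times\mathbb M;\R^3)$, independent of $\eps$, with $U=u^0+q+O(|Y|^3)$. If a dot denotes $\partial_t+U\cdot\nabla$, then
\begin{align}
&\mathbb F:=2\mu DU+\mu\alpha_1I-\mathbb S=O(|Y|^2),\qquad \dot H=\frac{\alpha_1J-\alpha/2}{RJ}+O(|Y|^2),\label{C1}\\
&f:=\dot U+\sigma\nabla H-\Div\mathbb S\quad\text{satisfies}\quad f=0,\quad \bt\cdot\curl f=0\quad\text{on }\Gamma .\label{C2}
\end{align}
\end{Lemma}

\begin{proof}
From $\partial_s\Gamma_t=\alpha\bt+\bom\times\bt$ and \eqref{grad} we get
\[
\nabla u^0=[\bom\times]-\tfrac12\alpha I+J^{-1}\big(\tfrac32\alpha\bt+\bom_s\times Y-\tfrac12\alpha_sY\big)\otimes\bt ,
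\]
where $\bom_s\times Y=\psi Y^\perp+((\bt\times\bom_s)\cdot Y)\bt$. In particular $\Div u^0=\bb\cdot Y/J$. Moreover,
\[
Dq=\beta(Y\otimes\bt+\bt\otimes Y)-\tfrac12(\bb\cdot Y)(I-\bt\otimes\bt)+O(|Y|^2).
\]
Since $2\beta-\frac12\alpha_s=3\alpha R_s/R$, the first relation in \eqref{C1} holds for $u^0+q$, and $g=\Div(u^0+q)=O(|Y|^2)$. We remove the divergence by adding the field $-J^{-1}Y\int_0^1l\,(Jg)(\Gamma+lY)\,dl=O(|Y|^3)$. We then cut off in a tubular shell around the curve. The divergence so created has mean zero, and we remove it by Bogovskii's operator after a Piola transformation to a fixed shell. This defines $U$.

The flow of $u^0$ preserves $m$ and $Y\cdot\bd_i/R$, and the volume element in these coordinates is $J$. Hence $(\partial_t+u^0\cdot\nabla)J=\bb\cdot Y$ and
\[
\dot H=\tfrac12\alpha H+\frac{\bb\cdot Y}{RJ^2}+O(|Y|^2).
\]
This is the second relation in \eqref{C1}.

On $\Gamma$ we have $\dot U=\Gamma_{tt}$, $\nabla H=-\partial_m(R\bt)$, $\Div\btau=2R_s/R$ and $\Div\mathbb S=\partial_m(\Phi\bt)$. So $f=0$ there by \eqref{string}. Since $\curl U=2\bom$ on $\Gamma$, the identity $\curl\dot U=(\curl U)^{\displaystyle\cdot}-DU\curl U$ gives
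\[
\bt\cdot\curl\dot U=2(\omega_t-\alpha\omega).
\]
The normal parts of $\btau\cdot\nabla Y^\perp$ and $Y^\perp\cdot\nabla\btau$ both equal $(R_s/R)Y^\perp+O(|Y|^2)$. The normal part of $\btau\cdot\nabla\btau$ is $\bk/J$ plus a multiple of $Y$. Up to a multiple of $Y$ and $O(|Y|^2)$, the normal part of $\Div\mathbb S$ is therefore
\[
3\mu\alpha_1\bk/J+\mu R^{-4}\partial_s(R^4\psi)\,Y^\perp .
\]
As $\bt\cdot(\bb\times\bk)=-\bk\cdot\bom_s$, we find $\bt\cdot\curl\Div\mathbb S=-3\mu\bk\cdot\bom_s+2\mu R^{-4}\partial_s(R^4\psi)$ on $\Gamma$. Now \eqref{spin} completes the proof of \eqref{C2}.
\end{proof}

\subsection{Relative energy}

We use the coordinates $(y,m)$ given by $Y=\eps R(y_1\bd_1+y_2\bd_2)$, and write $y=r\hat e$ with $\hat e=(\cos\theta,\sin\theta)$. Outside the tube $\{r<5\}$ we set $r=\infty$. The string solution predicts that the liquid fills $\tO(t)=\{r<1\}$, with indicator function $\tchi$.

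Let $\Theta(r)$ be smooth and nondecreasing, equal to $r^2-1$ for $r\le2$ and constant for $r\ge3$. Then $(\chi-\tchi)\Theta\ge0$. Let $A(t,m)=\int_{|y|<2}\chi\,dy$, so that $\eps^2R^2A$ is the area of a cross-section. With $w=u-U$, the \emph{relative energy} is
\begin{equation}\label{RE}
\begin{aligned}
\mathbb E={}&\frac1{2\eps^2}\int\rho_\chi|w|^2+\frac1{\eps^2}\Big|\eps P(\Omega)-\eps P(\tO)-\int(\chi-\tchi)H\Big|\\
&+\int_\T(A-\pi)^2\,dm+\int(\chi-\tchi)\Theta .
\end{aligned}
\end{equation}

\paragraph{Rescaling.}
In Section~\ref{sec:geo} and in the proof of Theorem~\ref{thm:main} we take $\eps$ as the unit of length and keep the unit of time. Thus positions and velocities are divided by $\eps$, and $\mathfrak D$ is divided by $\eps^3$. The variable $m$ is replaced by
\[
\xi=m/\eps\in\T_L=\R/L\mathbb Z,\qquad L=1/\eps,
\]
and $\partial_s=R^2\partial_\xi$. In Definition~\ref{def:weak} the density becomes $\eps^2\rho_\chi$ and the surface tension becomes $\sigma$. The formulas defining the comparison fields keep their form, except that now $f=\eps^2\dot U+\sigma\nabla H-\Div\mathbb S$.

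A function is called \emph{slow} if it is a smooth function of $(t,\eps x)$ or $(t,\eps\xi)$ that is otherwise independent of $\eps$. Then
\begin{itemize}
\item $R$, $\alpha$, $\Phi$, the frame, $J$, $H$, $\dot H$, $\alpha_1$, $\mathbb S$, $\mathbb F$ and $\nabla U$ are slow;
\item $\bk$, $R_s$, $\psi$, $\bb$, $k:=\partial_s\bd_1\cdot\bd_2$, $\nabla H$, $\eps^2\dot U$ and $f$ are $\eps$ times slow functions;
\item in the tube, $u^1:=U-u^0=q+O(\eps^2)=O(\eps)$ and $dx=J\,dy\,d\xi$ with $J=1+O(\eps)$.
\end{itemize}
In the new variables
\begin{equation}\label{RE2}
\mathbb E=\eps\big(\cK+|\cP|+\|A-\pi\|^2+\eps^2\cV\big),
\end{equation}
where
\[
\cK=\frac{\eps^2}2\int\rho_\chi|w|^2,\qquad \cP=P(\Omega)-P(\tO)-\int(\chi-\tchi)H,\qquad \cV=\int(\chi-\tchi)\Theta .
\]

Let $\Sigma=\mathbb S^1\times\T_L$ be the domain of $(\theta,\xi)$, and put $\be_r=Y/|Y|$, $\be_\theta=\bt\times\be_r$. For a Lipschitz function $h$ on $\Sigma$ close to $1$, the boundary of $\Omega_h=\{r<h\}$ satisfies
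\begin{equation}\label{normal}
n\,d\Hs=R^{-1}\big[J(h\be_r-h_\theta\be_\theta)-hh^\sharp\bt\big]d\theta\,d\xi,\qquad h^\sharp=R^3h_\xi+R_sh-kRh_\theta .
\end{equation}
This is the cross product of the $\theta$- and $\xi$-derivatives of $\Gamma+Rh\be_r$. It follows that
\begin{gather}
\btau\cdot n\,d\Hs=-h(R^2h_\xi-kh_\theta)\,d\theta\,d\xi,\qquad Y^\perp\cdot n\,d\Hs=-Jhh_\theta\,d\theta\,d\xi,\label{taun}\\
u^1\cdot n\,d\Hs=\big(-\tfrac14R\,\bb\cdot\be_r+O(\eps^2)\big)d\theta\,d\xi\qquad\text{on }\partial\tO .\label{u1n}
\end{gather}

\section{Sets of small relative energy}\label{sec:geo}

In this section the time is fixed, and all constants are uniform on $[0,T]$. We consider a set $\Omega$ of finite volume and perimeter with
\begin{equation}\label{small}
\cP\le\delta_0,\qquad \cV\le\delta_0,\qquad \eps\le\delta_0 .
\end{equation}
The small constant $\delta_0$ is chosen after all other constants of this section.

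\subsection{Cross-sections}

Part (a) of the first lemma is a planar variant of the inequality of Fusco and Julin \cite{FJ}. We prove it by Hurwitz's classical argument.

\begin{Lemma}\label{lem:plane}
Let $E\subset B_4\subset\R^2$ have finite perimeter and outer normal $\nu$. Put
\[
a=\sqrt{|E|/\pi},\qquad \delta=P(E)-2\pi a,\qquad e=\big(\delta+(a-1)^2\big)^{1/2}.
\]
There is a point $X$ with $|X|\le5$ and the following properties.
\begin{itemize}
\item[(a)] $\int_{\partial^*E}|\nu-(y-X)|^2+|E\triangle B_1(X)|^2\lesssim e^2$, and $|X|\lesssim e+|E\triangle B_1|$.
\item[(b)] $\big|\int_{\partial^*E}y-2\int_Ey\big|\lesssim e^2+e|X|$.
\item[(c)] Let $\mathcal I(E)=\int_{\partial^*E}F_1(y,\nu)+\int_EF_2(y)$, with $F_1,F_2$ bounded in $C^2_{\rm loc}$. Then $|\mathcal I(E)-\mathcal I(B_1)|\lesssim e+e^2+|X|$. If $F_1,F_2$ are even under $(y,\nu)\mapsto(-y,-\nu)$, then $|X|$ can be replaced by $|X|^2$.
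\end{itemize}
\end{Lemma}

\begin{proof}
If $e\ge1$, then $P(E)\lesssim e^2$ and we take $X=0$. Let $e<1$ and write $z=y-X$.

(a) By approximation in area and perimeter we may assume that $E\subset B_5$ is smooth. Let $P_1\ge P_2\ge\dots$ be the lengths of its boundary curves, and $P$ their sum. Since $4\pi|E|\le\sum P_i^2\le P_1P$, we have $P-P_1\le2\delta$. Let $X$ be the barycentre of the longest curve. The divergence theorem and Wirtinger's inequality give
\[
\int_{\partial E}|\nu-z|^2=P-4|E|+\int_{\partial E}|z|^2\le P-4|E|+\frac{P^3}{4\pi^2}+C\delta=2\pi a(1-a)^2+O(\delta).
\]
The field $\frac12(1-|z|^{-2})_+z$ has divergence $1_{\{|z|>1\}}$, and its length is at most $(|z|-1)_+\le|\nu-z|$. Hence $|E\setminus B_1(X)|\lesssim e$. Together with $\big||E|-\pi\big|\lesssim e$ and $|B_1(X)\triangle B_1|\gtrsim|X|$ this proves (a).

(b) We have
\[
2-(3-|z|^2)\,z\cdot\nu=|\nu-z|^2+(|z|^2-1)(z\cdot\nu-1)=O(|\nu-z|^2).
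\]
Multiply by $z/2$, integrate over $\partial^*E$ and apply the divergence theorem twice:
\[
\int_{\partial^*E}z-2\int_Ez=\frac52\int_E(1-|z|^2)z+O(e^2)=-\frac58\int_{\partial^*E}(1-|z|^2)^2\nu+O(e^2)=O(e^2).
\]
Replacing $z$ by $y$ adds $(P(E)-2|E|)X=O(e|X|)$.

(c) Write $F_1(y,\nu)=F_1(y,z)\,z\cdot\nu+O(|\nu-z|)$. The divergence theorem and (a) give $\mathcal I(E)=\mathcal I(B_1(X))+O(e)$. The function $X\mapsto\mathcal I(B_1(X))$ is $C^2$, and it is even if $F_1,F_2$ are even.
\end{proof}

Let $\mathsf v=|\Omega\cap\{r\ge3\}|$. Choose $r_0\in(3,4)$ such that the surface $\{r=r_0\}$ meets $\partial^*\Omega$ in a null set and meets $\Omega$ in area $\lesssim\mathsf v$. Put $\Omega'=\Omega\cap\{r<r_0\}$. Let $E_\xi$ be the sections of $\Omega'$ in the variable $y$, with the quantities $a,\delta,e,X$ of Lemma~\ref{lem:plane}.

We split $n=n_\perp+n_\parallel\bt$. The normal of $E_\xi$ has the components of $n_\perp/|n_\perp|$, and the coarea formula reads
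\begin{equation}\label{coarea}
\int_{\partial^*\Omega'}F|n_\perp|\,d\Hs=\int_{\T_L}\frac1R\int_{\partial^*E_\xi}FJ\,d\mathscr H^1d\xi .
\end{equation}
With $(c_\perp,c_\parallel)=(1,-R_s)/\sqrt{1+R_s^2}$, the tilt of the surface is measured by
\[
\Lambda=1-c_\perp|n_\perp|-c_\parallel n_\parallel=\tfrac12\big|(|n_\perp|,n_\parallel)-(c_\perp,c_\parallel)\big|^2 .
\]
Our basic quantities are
\begin{equation}\label{SG}
\mathcal T=\int_{\partial^*\Omega'}\Lambda,\qquad \cS=P(\Omega;\{r>r_0\})+\mathcal T+\int e^2d\xi,\qquad \cG=\big(\cS+\eps^2\cV+\eps^3\big)^{1/2}.
\end{equation}
Since $|\Theta|\gtrsim\min(|r-1|,1)$, Lemma~\ref{lem:plane}(a) gives
\begin{equation}\label{Vbound}
\mathsf v+\int|E_\xi\triangle B_1|^2d\xi\lesssim\cV,\qquad \|X\|^2\lesssim\cS+\cV .
\end{equation}
Since $1\lesssim\Lambda+|n_\perp|$, the part of $\partial^*\Omega'$ over a $\xi$-interval of length $l$ has area $\lesssim l+\cS$. For a functional $\mathcal F$ of sets we write $[\![\mathcal F]\!]=\mathcal F(\Omega')-\mathcal F(\tO)$.

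\begin{Lemma}\label{lem:exp}
Let $\mathcal R=\eps\cS+\cG(\eps\sqrt\cV+\eps^{3/2})$. If $g$ is slow and $g_0=g\circ\Gamma$, then
\begin{equation}\label{exp1}
\diff{\int_{\partial^*O}g-\int_O\frac{2gJ-g_0}{RJ}}=\int_{\partial^*\Omega'}g\Lambda+\int\frac{g_0}R\big(\delta-\pi(a-1)^2\big)d\xi+O(\mathcal R).
\end{equation}
If $F$ is slow and vanishes to second order on $\Gamma$, then
\begin{equation}\label{exp2}
\diff{\int_OF}=O(\mathcal R),\qquad \diff{\int_{\partial^*O}n\cdot\mathbb Fn}=O(\mathcal R).
\end{equation}
\end{Lemma}

\begin{proof}
Call a functional of a section \emph{negligible} if it equals $\eps^2\mathcal I+\eps^3\mathcal I'$, with $\mathcal I,\mathcal I'$ as in Lemma~\ref{lem:plane}(c) and $\mathcal I$ even. By \eqref{Vbound} and $L=1/\eps$,
\begin{equation}\label{negl}
\int\big(\eps(e^2+e|X|)+\eps^2(e+|X|^2)+\eps^3|X|\big)d\xi\lesssim\mathcal R .
\end{equation}
So negligible functionals contribute $O(\mathcal R)$ to $[\![\,\cdot\,]\!]$. Taylor's formula in $y$ now gives the first part of \eqref{exp2}.

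For the second part, replace $n$ by $c_\perp\nu+c_\parallel\bt$ and $d\Hs$ by $c_\perp^{-1}|n_\perp|d\Hs$. By \eqref{coarea} the resulting functional is negligible. The error is $\lesssim\eps^2\int\sqrt\Lambda$. For $\Omega'$ this is $\lesssim\eps^2\sqrt{(L+\cS)\cS}\lesssim\mathcal R$. For $\tO$ it is $O(\eps^3)$, because $\Lambda=O(\eps^4)$ on $\partial\tO$ by \eqref{normal}.

For \eqref{exp1}, split $g=g\Lambda+gc_\parallel n_\parallel+gc_\perp|n_\perp|$. The first term gives $\int_{\partial^*\Omega'}g\Lambda+O(\eps^3)$. The second gives the volume integral of $\bt\cdot\nabla(gc_\parallel)$. This integrand is $O(\eps^2)$ and is independent of $y$ up to $O(\eps^3)$, so the term is negligible.

For the third term we use \eqref{coarea}. Let $g_0+\eps g_1\cdot y$ be the first order Taylor polynomial of $gJ$ in $y$. Up to negligible terms, a section contributes $R^{-1}$ times
\[
g_0\big(P(E_\xi)-2\pi\big)+\eps g_1\cdot\int_{\partial^*E_\xi}y .
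\]
Here $P(E_\xi)-2\pi=\delta-\pi(a-1)^2+|E_\xi|-\pi$. By Lemma~\ref{lem:plane}(b) and \eqref{negl} we may replace the last integral by $2\int_{E_\xi}y$. Finally, $\int_E(g_0+2\eps g_1\cdot y)$ differs from $\int_E(2gJ-g_0)$ by a negligible functional.
\end{proof}

The choice $g=1$ yields
\begin{equation}\label{Pexp}
\cP=P(\Omega;\{r>r_0\})+\mathcal T+\int\frac{\delta-\pi(a-1)^2}R\,d\xi+O(\mathcal R+\mathsf v).
\end{equation}
For each $c>0$ and small $\eps$ we have $\mathcal R\le c\,\cS+C_c(\eps^2\cV+\eps^3)$. As $\mathsf v+\|a-1\|^2\lesssim\cV$, assumption \eqref{small} implies
\begin{equation}\label{Ssmall}
\cS\lesssim\delta_0 .
\end{equation}

\subsection{Lipschitz approximation}

The next proof uses the standard maximal function truncation. The point is that the exceptional sets are controlled by $\cS$ alone, without $\cV$.

\begin{Lemma}\label{lem:lip}
Let $\lambda>0$ be small, and let $\delta_0$ be small in terms of $\lambda$. There are a function $h$ on $\Sigma$ with $|h-1|+|\nabla h|\le C_0\lambda$ and a set $G\subset\Sigma$ such that the graph of $h$ over $G$ lies in $\partial^*\Omega'$ and has the same normal almost everywhere. Moreover,
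\begin{gather}
|\Sigma\setminus G|+\Hs(\partial^*\Omega\triangle\partial\Omega_h)\lesssim\cS,\qquad \mathsf v\le|\Omega\triangle\Omega_h|\lesssim\cS^{3/2},\label{lip1}\\
\mathcal T\ge\frac{1-C_0\lambda}2\int_GR^5h_\xi^2-C(\eps^2\cS+\eps^2\cV+\eps^3),\label{lip2}\\
\|h_\xi\|+\eps\|h-1\|+\eps\|h_\theta\|\lesssim\cG .\label{lip3}
\end{gather}
The constant $C_0$ is independent of $\lambda$. The other constants may depend on $\lambda$.
\end{Lemma}

\begin{proof}
We have $|\partial_\xi x\cdot n|\lesssim\sqrt\Lambda+\eps$. So the variation of $\xi\mapsto|E_\xi\triangle B_1|$ over a unit interval is $\lesssim\sqrt\cS+\eps$. With \eqref{Vbound} this gives
\begin{equation}\label{sup}
|E_\xi\triangle B_1|\lesssim\sqrt{\delta_0}\qquad\text{for a.e. }\xi .
\end{equation}

Call a point of $\partial^*\Omega'$ \emph{good} if $|r-1|\le\lambda$ and $|n-\be_r|\le\lambda$, and \emph{bad} otherwise. We claim that the bad points have area $\lesssim\cS$. Where $|n_\parallel|>\lambda/4$ we have $\Lambda\gtrsim1$. At the remaining bad points $|\nu-y|>\lambda/4$, and we count them by \eqref{coarea}. If $e\le c\lambda$ with $c$ small, then $|X|\le\lambda/8$ by \eqref{sup}, and these points have length $\lesssim e^2$ by Lemma~\ref{lem:plane}(a). If $e>c\lambda$, then $P(E_\xi)\lesssim e^2$. This proves the claim.

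Consider the rays $\{1/4<r<5\}$ with fixed $(\theta,\xi)$. Almost every ray meets $\Omega'$ in finitely many intervals, whose interior end points are the points of $\partial^*\Omega'$ on the ray. Good points are right end points, so
\[
\#\text{good}\le1+\#\text{bad},\qquad \int_\Sigma\#\text{bad}\lesssim\cS .
\]
A ray without bad points either misses $\Omega'$, or meets it in one interval starting at $1/4$ and ending at a good point. Let $G_0$ be the set of rays of the second kind. By \eqref{sup} and the relative isoperimetric inequality, the rays that miss $\Omega'$ have measure
\[
\lesssim\int|B_{1/2}\setminus E_\xi|\,d\xi\lesssim\int P(E_\xi;B_{1/2})\,d\xi\lesssim\cS .
\]
Hence $|\Sigma\setminus G_0|\lesssim\cS$.

Let $h_0=\frac14+\int_{1/4}^51_{\Omega'}\,dr$. In the coordinates $(r,\theta,\xi)$ the good part of the boundary has slope $O(\lambda)$. Therefore $h_0\in BV(\Sigma)$ and $|\nabla h_0|\le C_1\lambda\,d\theta\,d\xi+\mathsf m$, where $C_1$ is independent of $\lambda$ and $\mathsf m$ is a measure of mass $\lesssim\cS$. Let $G$ consist of the Lebesgue points of $h_0$ in $G_0$ at which the local maximal function of $\mathsf m$ is at most $\lambda$. Then $|\Sigma\setminus G|\lesssim\cS$, and $h_0|_G$ has Lipschitz constant $O(\lambda)$. We extend it to a function $h$ with the same Lipschitz constant and $|h-1|\le\lambda$.

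Up to null sets, $\partial^*\Omega\triangle\partial\Omega_h$ is covered by $\partial^*\Omega\cap\{r>r_0\}$, the bad points, and the good points and the graph over $\Sigma\setminus G$. Each has area $\lesssim\cS$. The inequality $|O|\lesssim P(O)^{3/2}$ holds in the rescaled space, uniformly in $\eps$, for sets of finite volume and small perimeter. Applied to $O=\Omega\triangle\Omega_h$ it completes \eqref{lip1}.

Over $G$ we have $(h-1)^2+h_\theta^2\lesssim|\nu-y|^2$. Lemma~\ref{lem:plane}(a), \eqref{Vbound} and \eqref{lip1} give
\[
\|h-1\|^2+\|h_\theta\|^2\lesssim\cS+\cV .
\]
With $J_h=J\sqrt{1+h_\theta^2/h^2}$, formula \eqref{normal} shows that on the graph
\[
\Lambda\,d\Hs=\frac hR\,\frac{c_\perp^2(h^\sharp-R_sJ_h)^2}{\sqrt{J_h^2+(h^\sharp)^2}+c_\perp(J_h+R_sh^\sharp)}\,d\theta\,d\xi .
\]
Here $h^\sharp-R_sJ_h=R^3h_\xi+O(\eps|h-1|+\eps|h_\theta|+\eps^2)$. Young's inequality gives \eqref{lip2}, and \eqref{lip3} follows.
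\end{proof}

\subsection{Korn's inequality}

Korn's inequality can fail in $\Omega$. We shall use the following substitute on balls. Its constant is independent of the ball by scaling.

\begin{Theorem}[Cagnetti, Chambolle and Scardia \cite{CCS}]\label{thm:CCS}
Let $B\subset\R^3$ be a ball, and let $z\in GSBD^2(B)$ have jump set $J_z$ and approximate symmetric gradient $e(z)$. There is $v\in H^1(B;\R^3)$ with
\[
|\{v\ne z\}|\le C\,\Hs(J_z)^{3/2},\qquad \|Dv\|_{L^2(B)}\le C\|e(z)\|_{L^2(B)} .
\]
\end{Theorem}

It applies to $z=\chi w$ with $w\in H^1(B)$, where $J_z\subset\partial^*\Omega$ and $e(z)=\chi Dw$. We combine it with a Whitney construction in the manner of Jones \cite{Jones} and with Griso's decomposition of rod displacements \cite{Griso}.

\begin{Lemma}\label{lem:korn}
Let $w\in H^1_{\rm loc}$ and $\cW=\|Dw\|_{L^2(\Omega)}+\eps\|w\|_{L^2(\Omega)}$. There is a field $\bar w\in H^1(\{r<2\})$ such that the set $\mathcal N=(\Omega\triangle\Omega_h)\cup\{x\in\Omega_h:\bar w\ne w\}$ satisfies
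\begin{equation}\label{K1}
|\mathcal N|\lesssim\cG^2,\qquad \|D\bar w\|+\eps\|\bar w\|_{H^1}\lesssim\cW .
\end{equation}
There are functions $\zeta,\vartheta:\T_L\to\R$ and $\eta,\phi:\T_L\to\R^2$ such that
\begin{gather}
\bar w=(\zeta-R\,\phi\cdot y)\,\bt+\eta_1\bd_1+\eta_2\bd_2+\vartheta Y^\perp+w',\label{K2}\\
\|w'\|_{H^1}+\|\partial_\xi(\zeta,\vartheta,\phi)\|+\|R^2\eta_\xi-\phi\|+\eps\|(\zeta,\eta,\vartheta,\phi)\|_{H^1}\lesssim\cW .\label{K3}
\end{gather}
\end{Lemma}

\begin{proof}
\emph{Step 1: balls with a small crack.}
The set $Z=\partial^*\Omega\cap\Omega_h$ has area $\lesssim\cS$. Let $\mathsf m$ be the image of $\Hs|_{Z\cap\{r>1/4\}}$ under the projection to $\Sigma$. For a small $\lambda_1$ to be fixed, let $G'$ be the set of points $\mathsf q\in\Sigma$ with $\mathsf m(B_l(\mathsf q))\le\lambda_1l^2$ for all $l\le1$. Then $|\Sigma\setminus G'|\lesssim\cS/\lambda_1$. Put
\[
d_0=\operatorname{dist}(\cdot,G')+\eps^4 .
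\]
Once $\lambda_1$ is fixed and $\delta_0$ is small, we have $0<d_0<1/16$ and $\int_\Sigma d_0\lesssim\cG^2$.

For $r<3$ define
\[
d(x)=\min\big\{\max(|h-r|,d_0),\tfrac18\big\},
\]
and let $x^*$ be the point with the same $(\theta,\xi)$ and with radial coordinate $\min\{r,h-d(x)\}$. For $r\le1/2$ we have $d=1/8$ and $x^*=x$. Both maps are uniformly Lipschitz, and
\[
|x^*-x|\lesssim d(x),\qquad d(x^*)=d(x),\qquad x^*=x\quad\text{if }h-r\ge d_0 .
\]
Since $h-r\ge d(x)$ at $x^*$, there is $c_1>0$, independent of $\lambda_1$, such that $B^*(x)=B(x^*,c_1d(x))\subset\Omega_h$ and $d\approx d(x)$ on $B^*(x)$.

If $d(x)$ is below a fixed small constant, then $B^*(x)$ projects into a ball of radius $Cd(x)$ centred in $G'$, because $d_0\le d$. Otherwise we use \eqref{Ssmall}. In both cases
\[
\Hs(Z\cap B^*(x))\le C(\lambda_1+\delta_0)\,d(x)^2 .
\]
We fix $\lambda_1$, and take $\delta_0$, so small that the exceptional set of Theorem~\ref{thm:CCS} for $\chi w$ fills at most a tenth of $B^*(x)$.

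\emph{Step 2: gluing.}
Let $c_2\ll c_1$. Cover $\{r\le2\}$ by a finite Whitney family of balls $B_i=B(x_i,c_2d_i)$, $d_i=d(x_i)$, with bounded overlap. Take a subordinate partition of unity with $|\nabla\varphi_i|\lesssim1/d_i$. The balls $B_i^*=B^*(x_i)$ also have bounded overlap, since $x\in B_i^*$ implies $d_i\approx d(x)$ and $|x_i-x|\lesssim d(x)$.

Let $v_i^*\in H^1(B_i^*)$ be given by Theorem~\ref{thm:CCS}, and put $k_i=\|\chi Dw\|_{L^2(B_i^*)}$. There is an infinitesimal rigid motion $a_i$ with $\|v_i^*-a_i\|_{L^2(B_i^*)}\lesssim d_ik_i$. If $B_i\cap B_j\ne\emptyset$, then $B_i^*\cap B_j^*$ fills more than half of each of the two balls. So $v_i^*=v_j^*$ on a set of measure $\gtrsim d_i^3$. Since $a_i-a_j$ is affine,
\[
\|a_i-a_j\|_{L^2(B_j)}\lesssim d_j(k_i+k_j).
\]
Set $v_i=v_i^*$ if $x_i^*=x_i$, and $v_i=a_i$ otherwise. Define $\bar w=\sum\varphi_iv_i$. On $B_j$ we have $\bar w-a_j=\sum_i\varphi_i(v_i-a_j)$. Taking symmetric gradients and summing over $j$, we get
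\[
\|D\bar w\|^2\lesssim\sum k_i^2\lesssim\|Dw\|_{L^2(\Omega)}^2 .
\]
If $h-r\ge2d_0$ at $x$, then $x_i^*=x_i$ for all $B_i\ni x$, provided that $c_2$ is small. So $\bar w=\chi w$ in $\Omega_h$ outside the layer $\{0<h-r<2d_0\}$ and the exceptional sets. Their total measure is
\[
\lesssim\int_\Sigma d_0+\sum_i\Hs(Z\cap B_i^*)^{3/2}\lesssim\cG^2 .
\]
Together with \eqref{lip1} this bounds $|\mathcal N|$.

\emph{Step 3: decomposition.}
Cover $\T_L$ by intervals $I_j$ whose lengths and overlaps are $\approx1$, with a uniformly smooth partition of unity $\varphi_j(\xi)$. The sets $\mathcal U_j=\{r<2,\ \xi\in I_j\}$ are $C^1$-small perturbations of cylinders of controlled size, so Korn's inequality holds on them uniformly. It gives infinitesimal rigid motions $\mathbf r_j$ with
\[
\|\bar w-\mathbf r_j\|_{H^1(\mathcal U_j)}+\|\mathbf r_j-\mathbf r_{j+1}\|_{H^1(\mathcal U_j)}\lesssim\|D\bar w\|_{L^2(\mathcal U_j\cup\,\mathcal U_{j+1})} .
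\]
As $\bar w=w$ on a part of $\Omega\cap\mathcal U_j$ of measure $\gtrsim1$, we also have
\[
\|\mathbf r_j\|_{H^1(\mathcal U_j)}\lesssim\|w\|_{L^2(\Omega\cap\,\mathcal U_j)}+\|D\bar w\|_{L^2(\mathcal U_j)} .
\]
This completes \eqref{K1}. Write $\sum\varphi_j\mathbf r_j=\mathbf a(\xi)+\mathbf o(\xi)\times Y$. The preceding bounds give
\[
\|\mathbf o_\xi\|+\|R^2\mathbf a_\xi-\mathbf o\times\bt\|+\eps\|(\mathbf a,\mathbf o)\|_{H^1}\lesssim\cW .
\]
Put $\zeta=\mathbf a\cdot\bt$, $\eta_i=\mathbf a\cdot\bd_i$, $\vartheta=\mathbf o\cdot\bt$ and $\phi_i=(\mathbf o\times\bt)\cdot\bd_i$. The frame has $\xi$-derivative $O(\eps)$, so \eqref{K2} and \eqref{K3} follow.
\end{proof}

\subsection{Coercivity}

Let $\varpi_0(r)$ be a smooth cut-off, equal to $1$ for $r\le2$ and to $0$ for $r\ge3$, and let $\varpi_1=\varpi_0y$. Let $j_\ell$ be a smooth, even, nonnegative mollifier on $\T_L$ of width $\ell\le1$. We introduce the moments of the sections and the \emph{viscous tension energy}
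\begin{equation}\label{moments}
p_i=\int(\chi-\tchi)\varpi_iJ\,dy,\qquad M_i=j_\ell*p_i,\qquad \cB=\frac1{2\pi}\int\Phi R^4|\partial_\xi M_1|^2d\xi .
\end{equation}
For fixed $\ell$ we have $|\cB|\lesssim\cV$ by \eqref{Vbound}, even without \eqref{small}. The corresponding moments of $\Omega_h$ are
\[
p_0^h=\frac12\int(h^2-1)\,d\theta,\qquad p_1^h=\frac13\int h^3\hat e\,d\theta .
\]
The sections have bounded area, so \eqref{lip1} and \eqref{Vbound} give
\begin{equation}\label{pp}
\big\||E_\xi|-\pi-p_0^h\big\|^2+\|A-\pi-p_0^h\|^2+\|p_i-p_i^h\|^2\lesssim\cS^{3/2}+\eps^2\cV .
\end{equation}
Together with \eqref{lip3}, this yields for fixed $\ell$
\begin{equation}\label{pG}
\|p_0^h\|+\eps\|p_1^h\|+\|\partial_\xi p_i^h\|+\|M_0\|+\|\partial_\xi M_1\|+\|M_1-p_1^h\|\lesssim\cG .
\end{equation}

\begin{Lemma}\label{lem:coer}
Assume \eqref{small} with $\delta_0$ small. Then
\begin{equation}\label{equiv1}
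\cG^2\approx|\cP|+\|A-\pi\|^2+\eps^2\cV+\eps^3 .
\end{equation}
If $N>0$ on $[0,T]\times\T$, or if $M_1=0$, then $\lambda$, $\ell$, a constant $K$ and $\delta_0$ can be fixed so that
\begin{equation}\label{equiv2}
\cG^2\approx\sigma\cP+\cB+K\big(\|M_0\|^2+\eps^2\cV+\eps^3\big).
\end{equation}
\end{Lemma}

\begin{proof}
Relation \eqref{equiv1} follows from \eqref{Pexp}, \eqref{Ssmall}, \eqref{lip1} and \eqref{pp}. By \eqref{pG}, the right side of \eqref{equiv2} is $\lesssim\cG^2$. It remains to bound it from below.

Suppose that $N>0$. Choose $\gamma\in(0,1/2)$ with $\Phi=N-\sigma R\ge-(1-2\gamma)\sigma R$. Put $\Pi=\int1_Gh^2h_\xi\hat e\,d\theta$. Then $\|\partial_\xi p_1^h-\Pi\|_{L^1}\lesssim\cS$, so by \eqref{pp} and Young's convolution inequality
\[
\|\partial_\xi M_1-j_\ell*\Pi\|^2\le C_\ell(\cS^{3/2}+\eps^2\cV).
\]
Bessel's inequality gives $|\Pi|^2\le\pi\int1_Gh^4h_\xi^2\,d\theta$. Jensen's inequality gives
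\[
\int R^5|j_\ell*\Pi|^2\le(1+C\eps)\int R^5|\Pi|^2 .
\]
Hence, with $C_2$ independent of $\lambda$,
\[
\cB\ge-(1-2\gamma)(1+C_2\lambda)\frac\sigma2\int_GR^5h_\xi^2-C_\ell(\cS^{3/2}+\eps^2\cV).
\]
We fix $\lambda$ so small that \eqref{lip2} turns this into
\[
\cB\ge-(1-\gamma)\sigma\mathcal T-C_\ell(\cS^{3/2}+\eps\cS+\eps^2\cV+\eps^3).
\]
If $M_1=0$, the last inequality is trivial. In both cases \eqref{Pexp} gives
\[
\sigma\cP+\cB\ge c\,\cS-C\|a-1\|^2-C_\ell(\cS^{3/2}+\eps\cS+\eps^2\cV+\eps^3),
\]
with $c,C>0$ independent of $\ell$. Since $\|p_0^h-j_\ell*p_0^h\|\le\ell\|\partial_\xi p_0^h\|$, estimates \eqref{pp} and \eqref{lip3} give
\[
\|a-1\|^2\le C\big(\|M_0\|^2+\ell^2\cG^2+\cS^{3/2}+\eps^2\cV\big),
\]
again with $C$ independent of $\ell$. We choose $\ell$ small, then $K$ large, and finally $\delta_0$ small.
\end{proof}

\section{Error estimates}\label{sec:err}

We now state the main result, in the original variables.

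\begin{Theorem}[Error estimates]\label{thm:main}
Let $\mu,\sigma>0$, and let $\Gamma$ be a strong solution of \eqref{string} on $[0,T]$. There are $\eps_0,c_0,C>0$ with the following property. Let $\eps\le\eps_0$, and let $(\chi,u)$ be a dissipative solution of \eqref{NS} on $[0,T']$, $T'\le T$, with
\begin{equation}\label{hyp}
\mathbb E(0)+\frac{\rho_g+\mu_g}{\eps^2}\le c_0\eps^3 .
\end{equation}
Assume one of the following:
\begin{itemize}
\item[(i)] $N>0$ on $[0,T]\times\T$;
\item[(ii)] $\Gamma$ is straight, and every $\Omega(t)$ is invariant under a nontrivial rotation about the $x_3$-axis.
\end{itemize}
Then for a.e.\ $t\in(0,T')$
\begin{equation}\label{main}
\mathbb E(t)+\frac{\mathfrak D(t)}{\eps^2}+\frac1{\eps^2}\int_0^t\!\!\int\mu_\chi|D(u-U)|^2\le C\Big(\mathbb E(0)+\eps^4+\frac{\rho_g+\mu_g}{\eps^2}\Big).
\end{equation}
\end{Theorem}

\begin{proof}
We work in the rescaled variables. The proof has three parts:
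\begin{itemize}
\item in Step 1 we test the weak formulation with the comparison fields;
\item in Steps 2--4 we estimate the resulting terms at a time at which \eqref{small} holds and $\cG\le\eps$;
\item in Step 5 we propagate these two conditions and apply Gronwall's lemma.
\end{itemize}

\paragraph{Step 1. The relative energy inequality.}
The density $\rho_\chi$ satisfies the same transport identity as $\chi$. We test it with $\frac12|U|^2$, test \eqref{W1} with $H$ and test \eqref{W3} with $U$. Combining the results with \eqref{W2}, we obtain
\begin{multline*}
\big[\cK+\sigma\cP\big]_0^t+\mathfrak D(t)+\int_0^t\!\!\int2\mu_\chi|Dw|^2\le\int_0^t(\sigma\mathcal Q+C\mathfrak D)\\
-\int_0^t\!\!\int\Big(\eps^2\rho_\chi\,w\cdot(\dot U+w\cdot\nabla U)+2\mu_\chi DU:Dw+\sigma\chi\,w\cdot\nabla H\Big),
\end{multline*}
where
\[
\mathcal Q=Q(\Omega)-\frac d{dt}\Big(P(\tO)-\int_{\tO}H\Big),\qquad Q(O)=-\int_{\partial^*O}n\cdot DU\,n-\int_O\dot H .
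\]
The support of $U$ has volume $O(\eps^{-3})$, and $\eps|\dot U|+|\nabla U|\lesssim1$. We apply Young's inequality to the integrals over the gas. With $\mathcal D=\int\mu_\chi|Dw|^2$ and $\mathsf g=\eps^{-3}(\rho_g+\mu_g)$, this gives
\begin{equation}\label{REI}
\big[\cK+\sigma\cP\big]_0^t+\mathfrak D(t)+\int_0^t\mathcal D\le\int_0^t\big(\sigma\mathcal Q-\mathcal L+C(\cK+\mathfrak D+\mathsf g)\big).
\end{equation}
Here, since $\Div w=0$ in $\Omega$,
\[
\mathcal L=\int_\Omega\Big((\eps^2\dot U+\sigma\nabla H)\cdot w+(\mathbb S+\mathbb F):Dw\Big).
\]
Note that $\cW^2\lesssim\mathcal D+\cK$.

\paragraph{Step 2. The surface terms.}
We claim that
\begin{equation}\label{Qest}
|\mathcal Q|\lesssim\cG^2 .
\end{equation}
First, $Q(\Omega)-Q(\Omega')=O(\cS)$ by \eqref{lip1}. Next, \eqref{C1} gives
\[
-n\cdot DU\,n=\tfrac12\alpha_1-\tfrac1{2\mu}\,n\cdot(\mathbb S+\mathbb F)n .
\]
We apply \eqref{exp1} with $g=\alpha_1/2$. By \eqref{C1}, its volume integrand differs from $\dot H$ by a slow function vanishing to second order on $\Gamma$. This difference and the term with $\mathbb F$ are covered by \eqref{exp2}. By \eqref{taun}, $n\cdot\mathbb Sn$ vanishes on $\partial\tO$ and is $O(h_\xi^2+\eps^2h_\theta^2)$ on $\partial\Omega_h$. By \eqref{lip1} and \eqref{lip3}, its integral over $\partial^*\Omega'$ is $O(\cG^2)$. Hence $[\![Q]\!]=O(\cG^2)$.

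The set $\tO$ moves with the velocity $u^0$. The first variation formula therefore gives
\[
Q(\tO)-\frac d{dt}\Big(P(\tO)-\int_{\tO}H\Big)=\int_{\partial\tO}(\Div n-H)\,u^1\cdot n,\qquad n=\frac{J\be_r-R_s\bt}{\sqrt{J^2+R_s^2}} .
\]
On $\partial\tO$ we have $\Div\be_r=H$, and thus
\[
\Div n-H=-\frac{R_s^2}{2R}-R_{ss}+O(\eps^3).
\]
The leading term is $O(\eps^2)$ and independent of $\theta$. The leading term in \eqref{u1n} has mean zero in $\theta$. So the integral is $O(\eps^4L)=O(\eps^3)$, and \eqref{Qest} follows.

\paragraph{Step 3. The terms linear in $w$.}
We apply Lemma~\ref{lem:korn} and claim that
\begin{equation}\label{Lest}
\mathcal L=\int\Phi R\,\phi\cdot\partial_\xi M_1\,d\xi+O(\cG\cW).
\end{equation}
We shall use the inequality
\begin{equation}\label{phiF}
\Big|\int\phi\cdot F\,d\xi\Big|\lesssim\cW\big(\|F\|+\eps^{-1}\|F_\xi\|\big).
\end{equation}
It follows from \eqref{K3} on replacing $\phi$ by $R^2\eta_\xi$ and integrating by parts.

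In $\mathcal L$ the coefficient of $w$ is $O(\eps)$ and that of $Dw$ is $O(1)$. By \eqref{K1} we may replace $(\Omega,w)$ by $(\Omega_h,\bar w)$, with an error $O(\cG\cW)$. The term with $\mathbb F$ is then $O(\eps^2\sqrt L\,\cW)=O(\cG\cW)$. Integration by parts yields
\begin{equation}\label{L2}
\mathcal L=\int_{\Omega_h}f\cdot\bar w+\int_{\partial\Omega_h}\bar w\cdot\mathbb Sn+O(\cG\cW).
\end{equation}

By \eqref{C2}, $f=\eps^2\mathbb A\,Y+O(\eps^3)$, where $\mathbb A$ is a slow matrix function of $\xi$ whose normal $2\times2$ block is symmetric. We insert \eqref{K2}. The remainder $O(\eps^3)$, the field $w'$ and the replacement of $J$ by $1$ each contribute $O(\eps^{3/2}\cW)$. Replacing $\Omega_h$ by $\tO$ then costs
\[
\eps^2\|h-1\|\,\|(\zeta,\eta,\vartheta,\phi)\|\lesssim\cG\cW .
\]
On the unit disc the terms with $\zeta$ and $\eta$ vanish because they are odd. The term with $\vartheta$ vanishes by the symmetry of $\mathbb A$. What remains is $\int\phi\cdot F$ with $F$ equal to $\eps^2$ times a slow function, and this is $O(\eps^{3/2}\cW)$ by \eqref{phiF}. So the first integral in \eqref{L2} is $O(\cG\cW)$.

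By \eqref{taun},
\[
\mathbb Sn\,d\Hs=-\Big(\big[\Phi hh_\xi+(\mu\psi-3\mu\alpha k)hh_\theta\big]\bt+O(\eps|h_\xi|+\eps^2|h_\theta|)\Big)d\theta\,d\xi .
\]
The $L^2$ norm of a trace on $\partial\Omega_h$ is bounded by the $H^1$ norm on $\{r<2\}$. By \eqref{lip3}, \eqref{K1} and \eqref{K3}, the remainder and $w'$ contribute $O(\cG\cW)$. We integrate the other terms in $\theta$, using
\[
\int hh_\theta\,d\theta=0,\qquad \int h^2h_\theta\,\hat e\,d\theta=-(p_1^h)^\perp,
\]
where $\perp$ denotes rotation by $\pi/2$. The result is
\[
-\int\Phi\zeta\,\partial_\xi p_0^h+\int\Phi R\,\phi\cdot\partial_\xi p_1^h-\int(\mu\psi-3\mu\alpha k)R\,\phi\cdot(p_1^h)^\perp .
\]
Now $\|\partial_\xi(\Phi\zeta)\|+\|\partial_\xi(\Phi R\phi)\|\lesssim\cW$. Integration by parts and \eqref{pG} show that the first term is $O(\cG\cW)$, and that $p_1^h$ may be replaced by $M_1$ in the second. The coefficient in the third term is $\eps$ times a slow function, so this term is $O(\cG\cW)$ by \eqref{phiF} and \eqref{pG}. This proves \eqref{Lest}.

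\paragraph{Step 4. The moments.}
We claim that
\begin{equation}\label{Mest}
\frac{d\cB}{dt}=\int\Phi R\,\phi\cdot\partial_\xi M_1\,d\xi+O(\cG^2+\cG\cW),\qquad
\Big|\frac d{dt}\big(\|M_0\|^2+\eps^2\cV\big)\Big|\lesssim\cG^2+\cG\cW .
\end{equation}
Let $\varphi$ be a smooth function of $(y,\xi)$ alone, constant for $r\ge3$. Then $\partial_t\varphi+u^0\cdot\nabla\varphi=0$. The volume of $\Omega$ is conserved, so $\varphi$ is admissible in \eqref{W1}. As $\Div u^0=-\Div u^1$, we obtain
\begin{equation}\label{transport}
\frac d{dt}\int(\chi-\tchi)\varphi=\int_\Omega w\cdot\nabla\varphi+\int(\chi-\tchi)\,u^1\cdot\nabla\varphi+\int_{\partial\tO}\varphi\,u^1\cdot n .
\end{equation}
In particular $\cV$, $\|M_0\|^2$ and $\cB$ are absolutely continuous in time.

Take $\varphi=\Theta$. The last term vanishes, and the middle one is $O(\eps\sqrt{L\cV})=O(\cG^2/\eps^2)$. By \eqref{K1}, the first equals
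\[
\int_{\partial\Omega_h}\Theta\,\bar w\cdot n-\int_{\Omega_h}\Theta\Div\bar w+O(\cG\cW/\eps).
\]
Here $|\Theta|\lesssim|h-1|$ on $\partial\Omega_h$, and $\Div\bar w=0$ a.e.\ in $\Omega_h\setminus\mathcal N$. So this expression is $O(\cG\cW/\eps^2)$, which proves the bound for $\cV$.

Next take $\varphi=j_\ell(\xi_0-\xi)\varpi_i(y)$. Then \eqref{transport} is a formula for $\partial_tM_i(\xi_0)$. We say that a function of $\xi_0$ is an \emph{error} if its $H^1(\T_L)$ norm is $\lesssim\cG+\cW$. This holds for $j_\ell*F$ and $j_\ell'*F$ whenever the $L^1$ or the $L^2$ norm of $F$ is $\lesssim\cG+\cW$.

The middle term of \eqref{transport} is an error by \eqref{Vbound}. By \eqref{u1n}, the last term is an error for $i=0$. For $i=1$ it is an error plus $j_\ell*F$, where $F$ is $\eps$ times a slow function. Its derivative is therefore $O(\cG)$ in $L^2$.

In the first term we may replace $(\Omega,w)$ by $(\Omega_h,\bar w)$ up to an error, since
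\[
\int_{\mathcal N\cap\Omega}|w|+\int_{\mathcal N\cap\Omega_h}|\bar w|\lesssim\cG\cW/\eps\le\cW .
\]
We have $\nabla\xi=R^2\bt/J$ and $\nabla y_i=\bd_i/R+O(\eps)$. The terms containing $w'$ or a factor $\eps$ are errors. What is left of the first term is $j_\ell*(S_i-\partial_\xi T_i)$, where
\[
S_0=0,\qquad S_1=(\pi+p_0^h)\frac\eta R+\vartheta\,(p_1^h)^\perp,\qquad T_i=R^2\int_{r<h}\varpi_i\,(\zeta-R\phi\cdot y)\,dy .
\]
By \eqref{K3} and $\cG\le\eps$,
\[
\cG\,\|(\zeta,\eta,\vartheta,\phi)\|_{L^\infty}\lesssim\cW .
\]
With \eqref{lip3}, \eqref{K3} and \eqref{pG}, this gives
\[
\|\partial_\xi T_i\|+\|p_0^h\eta\|+\|\partial_\xi(\vartheta p_1^h)\|\lesssim\cW .
\]
Moreover, \eqref{K3} gives $\|j_\ell*\partial_\xi(\eta/R)-R^{-3}\phi\|\lesssim\cW$. We conclude that
\[
\|\partial_tM_0\|+\|\partial_t\partial_\xi M_1-\pi R^{-3}\phi\|\lesssim\cG+\cW .
\]
In view of \eqref{moments} and \eqref{pG}, this proves \eqref{Mest}.

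\paragraph{Step 5. Gronwall's lemma.}
Under (ii) we have $J=1$, and the symmetry forces $M_1=0$. So Lemma~\ref{lem:coer} applies in both cases. Put
\[
\mathcal E=\cK+\mathfrak D+\sigma\cP+\cB+K\big(\|M_0\|^2+\eps^2\cV+\eps^3\big),\qquad \mathfrak D(0):=0 .
\]
By \eqref{REI}, we have $\mathcal E(t)+\frac12\int_0^t\mathcal D\le\mathcal Z(t)$ for a.e.\ $t$, where $\mathcal Z$ is the absolutely continuous function with $\mathcal Z(0)=\mathcal E(0)$ and
\[
\mathcal Z'=\sigma\mathcal Q-\mathcal L+C(\cK+\mathfrak D+\mathsf g)-\tfrac12\mathcal D+\frac d{dt}\Big(\cB+K\|M_0\|^2+K\eps^2\cV\Big).
\]
By \eqref{hyp} and \eqref{RE2}, $|\cP(0)|\le c_0\eps^2$ and $\cV(0)\le c_0$. Hence Lemma~\ref{lem:coer} gives
\[
\mathcal Z(0)+\mathsf g\lesssim\mathbb E(0)/\eps+\eps^3+\mathsf g\le(c_0+\eps_0)\eps^2 .
\]

We choose small constants in the order $\delta_0\gg\delta_1\gg\delta_2\gg c_0,\eps_0$. Let $[0,T^*]\subset[0,T']$ be the maximal interval on which $\cV\le\delta_1$ and $\mathcal Z\le\delta_2\eps^2$. For a.e.\ $t\le T^*$ we have
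\[
\sigma\cP\le\mathcal Z+|\cB|\lesssim\delta_2+\delta_1,
\]
so \eqref{small} holds. Then \eqref{equiv2} gives $\cK+\mathfrak D+\cG^2\lesssim\mathcal Z\le\delta_2\eps^2$. In particular $\cG\le\eps$ and $\cV\le\delta_1/2$.

We may therefore use \eqref{Qest}, \eqref{Lest} and \eqref{Mest}. The two integrals $\int\Phi R\,\phi\cdot\partial_\xi M_1$ cancel, and
\[
\mathcal Z'\le C\big(\cG^2+\cG\cW+\cK+\mathfrak D+\mathsf g\big)-\tfrac12\mathcal D\le C'(\mathcal Z+\mathsf g).
\]
Gronwall's lemma yields $\mathcal Z\le C(\mathcal Z(0)+\mathsf g)\le\delta_2\eps^2/2$ on $[0,T^*]$. Since $\cV$ and $\mathcal Z$ are continuous, $T^*=T'$. Estimate \eqref{main} now follows from \eqref{equiv1} and \eqref{RE2}.
\end{proof}

For prepared data the theorem gives the following rates.

\begin{Proposition}\label{prop:rate}
Assume (i) or (ii). Let $\Omega_0=\tO(0)$, $u_0=U(0)$ and $\rho_g+\mu_g\lesssim\eps^6$. Then, for small $\eps$ and a.e.\ $t$, every dissipative solution satisfies
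\[
\|A-\pi\|_{L^2(\T)}\lesssim\eps^2,\qquad \Big(\frac1{|\Omega|}\int_\Omega|u-U|^2\Big)^{1/2}\lesssim\eps^2,\qquad \frac{|\Omega\triangle\tO|}{|\Omega|}\lesssim\eps .
\]
If $\rho_g,\mu_g>0$, such solutions exist on $[0,T]$. For straight $\Gamma$ they can be chosen to satisfy (ii).
\end{Proposition}

\begin{proof}
We have $\mathbb E(0)=0$, hence $\mathbb E(t)\lesssim\eps^4$. As $|\Omega|=\pi\eps^2$, the first two bounds are contained in \eqref{RE}. The third follows from \eqref{RE2} and \eqref{Vbound}. Existence follows from Proposition~\ref{prop:ex}. For straight $\Gamma$ we choose $U$ axisymmetric, by averaging its extension over the rotations.
\end{proof}

\begin{Remark}
In the tube, $U=u^0+O(\eps^2)$ in the original variables. Thus, up to $O(\eps^2)$ in mean square, each cross-section translates with the velocity $\Gamma_t$, rotates with the angular velocity $\bom$ and contracts at the rate $\alpha/2$. So the theorem also justifies the torque balance \eqref{spin}.
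\end{Remark}

\section{Negative tension}\label{sec:neg}

A straight jet has negative tension where $v_z<-\sigma/(3\mu R)$. We show that in this case Theorem~\ref{thm:main} cannot be extended to flows without symmetry. We use the original variables.

\begin{Theorem}\label{thm:neg}
Let $\Gamma$ be a straight strong solution with $N(0,m_0)<0$ for some $m_0$. Then there are no constants $\eps_0,c_0,C>0$ such that \eqref{hyp} implies \eqref{main} for all $\eps\le\eps_0$ and all dissipative solutions on $[0,T]$.
\end{Theorem}

\begin{proof}
Suppose that such constants exist. We derive a linear equation for the sideways displacement, together with a bound which that equation cannot satisfy.

\emph{Step 1: perturbed solutions.}
For a smooth function $F(t,m)$, let $\varphi_F$ be a smooth, compactly supported, solenoidal field which near the axis equals
\[
\Big(F+\tfrac14F_{ss}(x_1^2-x_2^2),\ \ \tfrac12F_{ss}x_1x_2,\ \ -F_sx_1\Big).
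\]
It exists by the extension argument of Lemma~\ref{lem:U}, and
\[
D\varphi_F=-F_{ss}x_1\big(\tfrac32\be_3\otimes\be_3-\tfrac12I\big)+O(|Y|^2).
\]
Fix $F_0\in C^\infty(\T)$, and put $\varsigma=\eps^{7/4}$ and $\rho_g=\mu_g=\eps^6$. Proposition~\ref{prop:ex} provides solutions with data $\Omega_0=\tO(0)$ and $u_0=U(0)+\varsigma\varphi_{F_0}$. For these,
\[
\mathbb E(0)=\tfrac\pi2\varsigma^2\big(\|F_0\|^2+o(1)\big),
\]
so \eqref{hyp} holds for small $\eps$. By assumption, the left side of \eqref{main} is $\lesssim\varsigma^2(\|F_0\|^2+o(1))$. Hence \eqref{small} holds, and $\eps\cG^2=O(\varsigma^2)$ by \eqref{equiv1}.

By \eqref{RE} and \eqref{Vbound}, the functions
\[
\frac{\eps R}{\pi\varsigma}\int_{|y|<2}\chi\,y_1\,dy,\qquad \frac1{\pi\varsigma}\int_{|y|<2}\chi\,w_1\,dy
\]
are bounded in $L^\infty(0,T;L^2(\T))$. Along a subsequence they have weak-$*$ limits $\mathsf X$ and $\mathsf W$. The norms of these limits are at most $C\|F_0\|$, with $C$ independent of $F_0$.

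\emph{Step 2: the limit equation.}
Let $g=g_1(t,m)x_1+O(|Y|^2)$ be smooth with compact support. By \eqref{lip1}, and by \eqref{exp1} with $g_0=0$, we have weakly-$*$ in time
\begin{equation}\label{limits}
\frac1{\pi\eps^2\varsigma}\int_\Omega g\to\int_\T g_1\mathsf X,\qquad \frac1{\pi\eps\varsigma}\int_{\partial^*\Omega}g\to\int_\T\frac2R\,g_1\mathsf X .
\end{equation}
The neglected terms are $O(\eps^2/\varsigma+\varsigma)$. Taking $g_1=F$ in \eqref{W1}, we find
\begin{equation}\label{XW}
\mathsf X_t+\tfrac12\alpha\mathsf X=\mathsf W,\qquad \mathsf X(0)=0 .
\end{equation}

Next we use $\varphi=\varphi_F$ in \eqref{W3}, subtract the transport identity for $\rho_\chi$ tested with $U\cdot\varphi$, and divide by $\pi\eps^2\varsigma$. The defect, the gas terms and the term quadratic in $w$ tend to zero. So do the terms $Dw:D\varphi$ and $x_1n_3^2$, because $|D\varphi|+|x_1|\lesssim\eps$ in the tube and $n_3^2\lesssim\Lambda+\eps^2$. The liquid and the surface outside the tube are negligible by \eqref{lip1}. In the remaining terms,
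\begin{align*}
w\cdot\dot\varphi-\varphi\cdot(w\cdot\nabla U)&=\big(F_t+\tfrac12\alpha F\big)w_1+O(|Y||w|),\\
-\varphi\cdot\dot U-2\mu DU:D\varphi&=\big((\tfrac12\alpha_t-\tfrac14\alpha^2)F+N_mF_s+3\mu\alpha F_{ss}\big)x_1+O(|Y|^2),\\
n\cdot D\varphi\,n&=\tfrac12F_{ss}x_1(1-3n_3^2)+O(|Y|^2).
\end{align*}
Since $N_mF_s+(3\mu\alpha+\sigma/R)F_{ss}=(NR^2F_m)_m$, the limits \eqref{limits} give
\[
\mathsf W_t=\tfrac12\alpha\mathsf W+\big(\tfrac12\alpha_t-\tfrac14\alpha^2\big)\mathsf X+(NR^2\mathsf X_m)_m,\qquad \mathsf W(0)=F_0,
\]
in the sense of distributions. Together with \eqref{XW} this becomes
\begin{equation}\label{wave}
\mathsf X_{tt}=(NR^2\mathsf X_m)_m,\qquad \mathsf X(0)=0,\quad \mathsf X_t(0)=F_0,\qquad \|\mathsf X_t\|_{L^\infty L^2}\le C\|F_0\| .
\end{equation}

\emph{Step 3: Hadamard instability.}
Fix $0\ne F_*\in C_c^\infty(\R)$, and take $F_0(m)=F_*((m-m_0)/l)$ with $l$ small. By \eqref{wave}, the time derivatives of the functions $l^{-1}\mathsf X(lt,m_0+lm)$ are bounded in $L^\infty L^2$ uniformly in $l$. A weak limit $\mathsf X^*$ as $l\to0$ satisfies
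\[
\mathsf X^*_{tt}+c^2\mathsf X^*_{mm}=0\quad\text{in }(0,\infty)\times\R,\qquad c^2=-(NR^2)(0,m_0)>0 .
\]
Its data are $(0,F_*)$, and $\mathsf X^*_t\in L^\infty(0,\infty;L^2(\R))$. But the Fourier transform of $\mathsf X_t^*$ at frequency $\mathsf k$ equals $\cosh(c\mathsf kt)\widehat F_*(\mathsf k)$, whose $L^2$ norm is unbounded as $t\to\infty$. This is a contradiction.
\end{proof}

\section{Conclusion}

We have derived the viscous string equations and the slender jet equations from the Navier--Stokes system with surface tension. Theorem~\ref{thm:main} bounds the relative energy by its initial value, by $\eps^4$ and by the contribution of the gas, uniformly in the slenderness parameter. It applies to curved threads under positive tension and to symmetric straight jets under any tension. For prepared data the velocity and the relative cross-sectional area are accurate to order $\eps^2$. Theorem~\ref{thm:neg} shows that some condition on the tension is needed when there is no symmetry.

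Several questions remain open. We have not treated a tension that vanishes without changing sign, threads with nozzles or free ends, or the times near pinch-off. It would also be interesting to prove that the three-dimensional solutions stay smooth on the whole interval $[0,T]$.

\end{document}
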